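\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[table]{xcolor}
\usepackage[hidelinks]{hyperref}

\newtheorem{mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\len}[1]{\lVert #1\rVert}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\tail}{tail}

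\title{Exact Distances under Multiple Failures in Directed Graphs:\\ Almost Quadratic Space and Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{distance sensitivity oracle} stores a graph $\bG$ so that, given two vertices and a set $F$ of at most $f$ failed edges or vertices, it can return their distance in $\bG\setminus F$. In weighted directed graphs, oracles with near-quadratic size and fast queries are known for one failure [Demetrescu, Thorup, Chowdhury, Ramachandran, SICOMP 2008] and for two [Duan, Pettie, SODA 2009]. Duan and Pettie left open the case of any fixed number of failures. The compact exact oracles found since then [Duan, Ren, STOC 2022; Dey, Gupta, STOC 2024] handle only edge failures in undirected graphs.

We settle this problem up to a factor $n^{\eps}$ in the size. For all constants $f\ge 1$ and $\eps>0$, and every directed graph with real weights and no negative cycle, we show the following.
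\begin{enumerate}[(a)]
\item There is an exact deterministic oracle for $f$ edge or vertex failures with size $\Oh(n^{2+\eps})$ and query time $\Oh(1)$. For polylogarithmic query time, the previous size bound was $\Ot(n^f)$. For constant query time, it was $\Oh(n^4)$ even with edge failures in undirected graphs.
\item There is a set of $\Oh(n^{2+\eps})$ paths such that every distance under $f$ edge failures is realized by concatenating $\Oh(1)$ of them.
\end{enumerate}
The proof has parallels with the shared-segment and proxy-term approach of Hiken, Kirkpatrick, Nogler and Vassilevska Williams for one failure.
\end{abstract}

\section{Introduction}

A network that is mostly stable may still lose a few links or nodes at any moment. In the \emph{sensitivity} setting we preprocess the intact network once. Each query then names a small set of failures and asks about the network that remains. The failures of one query have no effect on the next.

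This paper concerns exact distances. An \emph{$f$-failure distance sensitivity oracle} ($f$-DSO) for a graph $\bG$ with $n$ vertices receives vertices $x,y$ and a set $F$ of at most $f$ edges or vertices, and returns $d_{\bG\setminus F}(x,y)$. We treat $f$ as a constant, and $\Ot(\cdot)$ hides polylogarithmic factors in $n$.

\paragraph{What One Can Hope For:}
Without failures, the distance matrix has size $\Oh(n^2)$ and answers queries in constant time. An oracle needs $\Omega(n^2)$ bits in the worst case, since its answers determine the edges of any unweighted input graph. The best conceivable outcome is therefore that a constant number of failures costs essentially nothing in either size or query time.

\paragraph{Previous Results for One and Two Failures:}
For $f=1$, Demetrescu, Thorup, Chowdhury and Ramachandran~\cite{DTCR08} achieved size $\Oh(n^2\log n)$ and constant query time in weighted directed graphs. Bernstein and Karger~\cite{BK08,BK09} showed how to build such an oracle quickly. Recently, Hiken, Kirkpatrick, Nogler and Vassilevska Williams~\cite{HKNV26} showed that a $1$-DSO and a system of canonical shortest paths yield the diameter after every single edge failure in $\Ot(n^2)$ further time.

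For $f=2$, Duan and Pettie~\cite{DP09} obtained size $\Oh(n^2\log^3 n)$ and query time $\Oh(\log n)$. They raised the possibility of handling any fixed number of failures, and judged that it would need a fundamentally different approach.

\paragraph{Previous Results for More Failures:}
Every published oracle for $f\ge3$ that we know of makes one of four concessions.
\begin{enumerate}[(1)]
\item \textbf{The exponent of the size grows with $f$.} Storing a $2$-DSO for each set of $f-2$ vertices gives size $\Ot(n^f)$~\cite{DP09}. Harada and Terao~\cite{HT26} answer edge-failure queries in constant time after $\Oh(n^{f+2})$ preprocessing.
\item \textbf{Queries take polynomial time.} This applies to the oracles of Weimann and Yuster~\cite{WY13}, van den Brand and Saranurak~\cite{BS19}, and Karczmarz and Sankowski~\cite{KS23}.
\item \textbf{The graph is undirected and only edges fail.} Duan and Ren~\cite{DR22} achieve size $\Oh(n^4)$ and constant query time. For integer weights at most $W$, Dey and Gupta~\cite{DG24} achieve size $\Oh(n^2\log^2(nW))$ and query time $(\log(nW))^{\Oh(f^2)}$.
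\item \textbf{Answers are approximate.} See \cite{CCFK17} for edge failures and \cite{DGR21,Lon26} for vertex failures, all in undirected graphs.
\end{enumerate}
The oracles in (3) rely on the \emph{restoration lemma} of Afek et al.~\cite{ABKCM02}. It says that in an undirected graph, a shortest path avoiding $f$ edges consists of at most $f+1$ shortest paths of $\bG$ and at most $f$ further edges. This fails in directed graphs already for $f=1$. Take a long path of unit weights and an edge $(s,t)$ of weight zero, and join every path vertex to $s$, and $t$ to every path vertex, with weight zero. After $(s,t)$ fails the long path must be used, although none of its edges is a shortest path of $\bG$.

\subsection*{Our Results}

Our oracle makes none of the four concessions.

\begin{mtheorem}\label{thm:main}
Fix an integer $f\ge1$ and a real $\eps>0$. Every directed graph $\bG$ with $n$ vertices, real weights and no negative cycle has a deterministic oracle of size $\Oh(n^{2+\eps})$ with the following guarantee. Given vertices $x,y$ and a set $F$ of at most $f$ edges and vertices, it returns $d_{\bG\setminus F}(x,y)$ in $\Oh(1)$ time. It can also list a shortest path in $\Oh(1)$ time per edge, and it can be built in polynomial time.
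\end{mtheorem}

The bounds do not depend on the weights. Table~\ref{tab:results} compares them with earlier work. Standard reductions give two further settings.

\begin{corollary}\label{cor:updates}
The bounds of Main Theorem~\ref{thm:main} also hold
\begin{enumerate}[(i)]
\item for undirected graphs with nonnegative weights; and
\item when the $f$ changes may include edge insertions and weight changes that create no negative cycle.
\end{enumerate}
\end{corollary}

\begin{table}[t]
\centering\small
\caption{Exact oracles for constant $f$. Integer weights have absolute value at most $W$, and $\mu\in[0,1]$ is a parameter. The new bound is highlighted.}\label{tab:results}
\smallskip
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lllll}
\hline
Failures & Setting & Size & Query & Ref.\\
\hline
$1$ edge or vertex & directed & $\Oh(n^2\log n)$ & $\Oh(1)$ & \cite{DTCR08}\\
$2$ edges or vertices & directed & $\Oh(n^2\log^3 n)$ & $\Oh(\log n)$ & \cite{DP09}\\
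$f\ge2$ vertices & directed & $\Ot(n^f)$ & $\Ot(1)$ & \cite{DP09}\\
$f\ge 2$ edges & directed & $\Oh(n^{f+2})$ & $\Oh(1)$ & \cite{HT26}\\
$f$ edges & directed, integer & $\Ot(Wn^{2+\mu})$ & $\Ot(Wn^{2-\mu})$ & \cite{BS19}\\
$f$ edges & undirected & $\Oh(n^4)$ & $\Oh(1)$ & \cite{DR22}\\
$f$ edges & undirected, integer & $\Oh(n^2\log^2(nW))$ & $(\log(nW))^{\Oh(f^2)}$ & \cite{DG24}\\
\rowcolor{yellow!40}
$f$ edges or vertices & directed & $\Oh(n^{2+\eps})$ & $\Oh(1)$ & Main Thm.~\ref{thm:main}\\
\hline
\end{tabular}
\end{table}

The proof also shows that restoration is possible in directed graphs if the base set of shortest paths is enlarged by a factor $n^\eps$.

\begin{mtheorem}\label{thm:restore}
For $f$, $\eps$ and $\bG$ as above, there is a set $\cP$ of $\Oh(n^{2+\eps})$ paths with the following property. Whenever $F$ is a set of at most $f$ edges and $y$ is reachable from $x$ in $\bG\setminus F$, some shortest path from $x$ to $y$ in $\bG\setminus F$ is a concatenation of $\Oh(1)$ paths of $\cP$.
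\end{mtheorem}

\subsection*{A Note on Constants and Preprocessing}

The hidden constants depend only on $f$ and $\eps$, but they are very large, because we bound the query time with Ramsey's theorem. The exponent of the preprocessing time grows with $f$, as it does in~\cite{DR22}. We do not know whether it can be made independent of $f$, or whether the factor $n^\eps$ can be made polylogarithmic.

\section{Technical Overview}

We consider edge failures only, and write $Q$ for the shortest path from $x$ to $y$ in $\bG\setminus F$.

\paragraph{A related approach:}
Hiken et al.~\cite{HKNV26} treat together all shortest paths that share a segment between two centers. As a single failure moves along the segment, the replacement distance is a minimum of a few terms. Since the terms that matter are monotone, each pair changes its behavior at only two positions. Terms that are not available are replaced by proxies.

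Our proof has analogues of these three ingredients: segments shared by many pairs, a bounded number of changes along each segment, and proxies. With several failures, the right segments need not lie on shortest paths of $\bG$, and finding them is our main task.

\paragraph{Splitting a query:}
As in the oracle of Duan and Ren~\cite{DR22}, each pair $(u,v)$ either supplies the answer from a table, or supplies a constant number of vertices, one of which lies on the wanted path. We then continue with the new vertices as endpoints. In undirected graphs, the restoration lemma bounds the number of rounds. We need another measure of progress.

\paragraph{Shared blocks:}
We choose a hierarchy of centers in the manner of~\cite{BK08,BK09}, with a constant number of levels. A \emph{block} is a path between consecutive centers of one level. Given $F$, we associate with each vertex $u$ a constant number of blocks $\cH^+_F(u)$, and with each vertex $v$ a constant number of blocks $\cH^-_F(v)$. They are the blocks around failures on heavy paths of certain shortest path trees out of $u$ and into $v$.

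Let $R$ be a shortest path from $u$ to $v$ under some other set of failures. We call $R$ a \emph{proxy}. The central lemma (Lemma~\ref{lem:shared}) says that $R$ has a short list of blocks with the following property. If $R$ is shorter than the true answer, then one listed block contains a failure and belongs to both $\cH^+_F(u)$ and $\cH^-_F(v)$.

To prove this, we repeatedly take a shortest path from $u$ to $v$ and look at the block around its last failure. If the block lies on $R$, we are done. Otherwise we delete it and reroute $R$ around it. The true answer may use the deleted blocks, and in a directed graph it may do so in complicated ways. This does no harm, because only the proxy has to survive.

\paragraph{One pair:}
For each pair we build a tree of constant depth, in the spirit of the fault-tolerant trees of~\cite{CCFK17}. A node knows some failures up to the blocks containing them. Shortest paths under $f$ failures have bounded VC-dimension, so LP duality gives the node a constant number of edges and proxies with the following guarantee. Either the wanted path uses one of the edges, or one of the proxies is no longer than it and avoids all failures in the known blocks.

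In the second case, the proxy is the answer or it reveals a new failure. In the first case, we shrink a block so that it excludes the edge. After a constant number of steps we have the answer, or we have found three edges of the wanted path at three different scales around one failure.

\paragraph{Many pairs:}
Along a fixed block, $Q$ changes scale only a constant number of times (Lemma~\ref{lem:cuts}). Splitting at the middle one of the three edges separates two such changes, so it makes progress on that block. Different pairs may work on different blocks. However, each block comes from a constant-size list of the source \emph{and} from a constant-size list of the target. In a long nested sequence of pairs, Ramsey's theorem therefore forces several pairs to use the same block, and this bounds the number of rounds.

\paragraph{Finding failures on stored paths:}
The query must find the failures on a proxy, but there is no room to store the vertices of all proxies. We apply the analysis above to the proxy itself. It shows that every vertex of a proxy is reached by a stored subpath from one of a constant number of \emph{anchors}. Membership then reduces to ancestor tests in tries.

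\section{Preliminaries}

\paragraph{Conventions.}
Let $\bG=(V,E)$ be a simple directed graph with real weights and no negative cycle. We use a RAM with $\Theta(\log n)$-bit words and with cells for reals, which are only added and compared. Size counts words and cells. We fix
\[
\Delta=f(2f+3)\qquad\text{and}\qquad L=\lceil (f\Delta+2)/\eps\rceil .
\]
A quantity is \emph{bounded} if it is at most a function of $f$ and $\eps$. A \emph{failure set} is a set of at most $f$ edges. Vertex failures are handled in Section~\ref{sec:together}.

\paragraph{Paths and ties.}
Paths are simple, and we identify a path with its edge set when convenient. We write $P[a,b]$ for the subpath of $P$ from $a$ to $b$, and $\circ$ for concatenation. The \emph{position} of a vertex on $P$ is the number of edges before it.

Number the edges $1,\dots,|E|$, and give edge $i$ the length $(\text{weight},1,2^i)$. Lengths are added coordinatewise and compared lexicographically, and $\len{P}$ denotes the length of $P$. Every cycle has positive length, and distinct paths with the same endpoints have distinct lengths. Hence in every subgraph $\bH$, the shortest walk $\pi_{\bH}(u,v)$ is unique if $v$ is reachable from $u$. It is a path, and its subpaths are shortest as well. The oracle stores only the first two coordinates of a length.

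A \emph{replacement path} is a path $\pi_{\bG\setminus F}(u,v)$ for some failure set $F$. Its subpaths are replacement paths for the same $F$.

\begin{observation}\label{obs:cross}
Let $P$ and $P'$ be shortest paths in $\bG\setminus F$ and $\bG\setminus F'$, respectively, and let $a$ precede $b$ on both. If $P[a,b]\ne P'[a,b]$, then $P[a,b]$ contains an edge of $F'$ or $P'[a,b]$ contains an edge of $F$.
\end{observation}
\begin{proof}
Otherwise both subpaths are shortest in $\bG\setminus(F\cup F')$.
\end{proof}

\paragraph{Heavy paths.}
For a subgraph $\bH$, the paths $\pi_{\bH}(u,\cdot)$ form the \emph{out-tree} of $u$, and the paths $\pi_{\bH}(\cdot,v)$ form the \emph{in-tree} of $v$. The edges of such a tree can be partitioned into directed \emph{heavy paths} so that the path between the root and any vertex uses edges of at most $1+\log_2 n$ of them~\cite{ST83}. We fix one such partition for every subgraph, root and direction.

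\paragraph{Set systems.}
A set $A$ is \emph{shattered} by a set system if every subset of $A$ is the intersection of $A$ with a member of the system. The \emph{VC-dimension} is the largest size of a shattered set.

\begin{theorem}[\cite{VC71,Ass83}]\label{thm:vc}
Let $(X,\mathcal R)$ be a finite set system of VC-dimension at most $d$.
\begin{enumerate}[(i)]
\item For every probability distribution $\mu$ on $X$ and every $\delta>0$, there is a nonempty multiset $Y$ of elements of $X$, whose size is at most a function of $d$ and $\delta$, such that $\bigl|\,|Y\cap R|/|Y|-\mu(R)\bigr|<\delta$ for all $R\in\mathcal R$.
\item The dual system, with ground set $\mathcal R$ and members $\{R: g\in R\}$ for $g\in X$, has VC-dimension less than $2^{d+1}$.
\end{enumerate}
\end{theorem}

\paragraph{Searching intervals.}
We use the following standard structure.

\begin{lemma}\label{lem:search}
Any $N$ disjoint intervals of integers in $[0,n^{\Oh(1)}]$ can be stored in size $\Oh(1+Nn^{1/L})$ so that the interval containing a given integer, if any, is found in $\Oh(1)$ time.
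\end{lemma}
\begin{proof}
Put the endpoints in a digit trie whose base is a power of two of order $n^{1/L}$. The trie has bounded depth. Each inner node has an array indexed by the next digit. An entry points to a child if there is one. Otherwise its range of integers contains no endpoint, and the entry stores their common answer. Leaves store their own answers.
\end{proof}

\section{Shared Blocks}

We define blocks in Section~\ref{sec:blocks} and prove the central lemma in Section~\ref{sec:shared}. In Section~\ref{sec:cuts} we describe how a replacement path can run along a block.

\subsection{Centers and Blocks}\label{sec:blocks}

Let $\cS_0$ be the set of shortest paths of $\bG$. For $i\ge1$, let $\cS_i$ be the set of shortest paths in all graphs obtained from $\bG$ by deleting the edges of at most $i$ paths of $\cS_{i-1}$. These sets are increasing and closed under subpaths, and $|\cS_i|\le n^2(|\cS_{i-1}|+1)^i$. We call the paths in $\cS_f$ \emph{admissible}. There are $n^{\Oh(1)}$ of them.

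Set $\Lambda=\lceil 2n^{1/L}(1+\ln|\cS_f|)\rceil=\Ot(n^{1/L})$ and $C_0=V$. Given $C_k$, choose $C_{k+1}\subseteq C_k$ so that
\begin{equation}\label{eq:centers}
\text{every admissible path with at least $\Lambda$ vertices of $C_k$ has a vertex of $C_{k+1}$.}
\end{equation}
The greedy algorithm hits $N$ subsets of $C_k$, each of size at least $\Lambda$, with at most $(1+\ln N)|C_k|/\Lambda$ elements~\cite{Lov75}. So we can ensure $|C_{k+1}|\le |C_k|/(2n^{1/L})$, and then $C_L=\emptyset$.

\begin{definition}
For $0\le k<L$, a path with at least one edge is a \emph{$k$-block} if its endpoints are in $C_k$ and none of its inner vertices is. A \emph{block} is a $k$-block for some $k$. The \emph{blocks of a path} are its subpaths that are blocks.
\end{definition}

Every edge is a $0$-block. On a fixed path, an edge lies in at most one $k$-block for each $k$. If a $j$-block and a $k$-block of the same path share an edge and $j\le k$, then the first is contained in the second. Hence the inclusion-maximal blocks of a path partition its edges.

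\begin{lemma}\label{lem:partition}
An admissible path has at most $2L\Lambda$ maximal blocks.
\end{lemma}
\begin{proof}
Let $B$ be a maximal block, and let $k$ be largest such that $B$ is a $k$-block. Suppose the path has a vertex of $C_{k+1}$ at or before the start of $B$, and another at or after its end. Then $B$ lies in a $(k+1)$-block, which contradicts the maximality of $B$ or of $k$. So $B$ starts strictly before all vertices of $C_{k+1}$ on the path, or ends strictly after all of them. By~\eqref{eq:centers}, each case allows fewer than $\Lambda$ blocks for each $k$.
\end{proof}

\begin{definition}\label{def:H}
Let $F$ be a failure set. A sequence of at most $f$ blocks $B_1,B_2,\dots$ is an \emph{out-sequence of $u$} if each $B_j$
\begin{enumerate}[(i)]
\item contains an edge of $F$, and
\item is a subpath of a heavy path of the out-tree of $u$ in $\bG\setminus(B_1\cup\dots\cup B_{j-1})$.
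\end{enumerate}
Let $\cH^+_F(u)$ be the set of blocks that occur in out-sequences of $u$. Define \emph{in-sequences of $v$} and $\cH^-_F(v)$ in the same way, using in-trees.
\end{definition}

Given $B_1,\dots,B_{j-1}$, the block $B_j$ is determined by an edge of $F$ and a level, because the edge lies on at most one heavy path. Therefore
\begin{equation}\label{eq:Hsize}
|\cH^+_F(u)|,\ |\cH^-_F(v)|\le f(fL)^f .
\end{equation}
These sets are used only in the analysis.

\subsection{Finding a Shared Block on a Proxy}\label{sec:shared}

\begin{lemma}\label{lem:shared}
For every replacement path $R$ from $u$ to $v\neq u$, there is a set $\cB(R)$ of $\Ot(n^{f/L})$ admissible blocks of $R$ with the following property. If $F$ is a failure set such that $\pi_{\bG\setminus F}(u,v)$ exists and is longer than $R$, then some $B\in\cB(R)$ contains an edge of $F$ and belongs to $\cH^+_F(u)\cap\cH^-_F(v)$.
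\end{lemma}

\begin{proof}
Let $R$ be shortest in $\bG\setminus F'$, where $F'$ is a failure set. A \emph{state} is a pair $(\bH,a)$, consisting of a subgraph $\bH$ and a vertex $a$ of $R$, such that
\[
W=R[u,a]\circ S,\qquad\text{where } S=\pi_{\bH}(a,v),
\]
is a path in $\bH$ with $\len{W}\le\len{R}$. The initial state is $(\bG,v)$, for which $W=R$. We build a tree of states that does not depend on $F$.

\subparagraph*{Steps and jumps:}
Fix a state and let $P=\pi_{\bH}(u,v)$. Set $z_0=u$. While $z_{j-1}\ne v$, let $z_j$ be the first vertex of $W$ that lies on $P$ strictly after $z_{j-1}$. By definition,
\begin{equation}\label{eq:record}
\text{$z_j$ is the only vertex of $W[u,z_j]$ that lies on $P$ strictly after $z_{j-1}$.}
\end{equation}
In particular, the $z_j$ appear in the same order on $W$ and $P$. Call $P[z_{j-1},z_j]$ a \emph{step} if it equals $W[z_{j-1},z_j]$, and a \emph{jump} otherwise.

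A jump $P[z_{j-1},z_j]$ shares no edge with $W[u,z_j]$. If the jump has an inner vertex, this follows from~\eqref{eq:record}. If it is a single edge, then it would be a step if $W$ used it.

There are at most $f+1$ jumps. To see this, first suppose that $z_j$ lies on $R[u,a]$. Then $R[z_{j-1},z_j]$ is a path in $\bH$, so a jump between these vertices is strictly shorter than it and must contain an edge of $F'$. This accounts for at most $f$ jumps. If $z_{j-1}$ lies on $S$, then both subpaths are shortest in $\bH$ and we have a step. At most one index $j$ falls under neither case.

\subparagraph*{Construction:}
Cut $P$ at the endpoints of jumps, and at $a$ if $a$ is on $P$. Also cut it between any two consecutive edges that belong to different heavy paths, in either the out-tree of $u$ or the in-tree of $v$ in $\bH$. Partition each of the resulting $\Oh(\log n)$ pieces into its maximal blocks. Each such block $B$ lies on a heavy path of both trees, and is of one of three kinds.
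\begin{enumerate}[(1)]
\item $B$ consists of steps and is a subpath of $R[u,a]$. We add $B$ to $\cB(R)$.
\item $B$ consists of steps and is a subpath of $S$. We ignore $B$.
\item $B$ lies in a jump $P[z_{j-1},z_j]$. We create a child state $(\bH\setminus B,a')$, where $a'$ is the earlier of $a$ and $z_j$ on $W$.
\end{enumerate}
We check that the child in (3) is a state. Let $W'=W[u,z_j]\circ P[z_j,v]$. By~\eqref{eq:record} this is a path. It avoids $B$, and $\len{W'}\le\len{W}$ because $P$ is shortest in $\bH$. If $a'=z_j$, then $W'=R[u,z_j]\circ P[z_j,v]$. Otherwise $z_j$ lies on $S$, so $S[z_j,v]=P[z_j,v]$ and $W'=W$. In both cases, the part of $W'$ after $a'$ is shortest in $\bH$ and avoids $B$. It is therefore shortest in $\bH\setminus B$.

We process all states of depth less than $f$ in this way. By induction, the path $P$ at depth $i$ belongs to $\cS_i$, so all pieces and blocks are admissible. By Lemma~\ref{lem:partition}, each state has $\Ot(n^{1/L})$ blocks. Thus $|\cB(R)|=\Ot(n^{f/L})$.

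\subparagraph*{Correctness:}
Given $F$, we descend from the initial state and maintain two invariants. The blocks $B_1,\dots,B_i$ deleted so far form both an out-sequence of $u$ and an in-sequence of $v$. The path $S$ avoids $F$.

Consider a state of depth $i<f$. Since $\len{P}\le\len{W}\le\len{R}<\len{\pi_{\bG\setminus F}(u,v)}$, the path $P$ contains an edge of $F$. Let $e$ be the last such edge, and let $B_{i+1}$ be the block of our partition that contains it. This block extends both sequences, so it belongs to $\cH^+_F(u)\cap\cH^-_F(v)$.

If $B_{i+1}$ is of kind (1), we are done. It is not of kind (2), because $S$ avoids $F$. If it is of kind (3), we move to its child. The new path $S$ is either the old one or $P[z_j,v]$. The latter comes after $e$ on $P$, so the invariants hold again.

Each move deletes a new edge of $F$ from $\bH$. At depth $f$, the path $W$ would therefore avoid $F$ and be shorter than $\pi_{\bG\setminus F}(u,v)$. Hence we reach a block of kind (1) earlier.
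\end{proof}

\subsection{Replacement Paths along a Block}\label{sec:cuts}

Fix a failure set $F$. A \emph{label} is a pair $\ell=(B,e)$, where $B$ is a block that is also a replacement path, and $e\in B\cap F$. Let $\Gamma^+(u)$ be the set of labels with $B\in\cH^+_F(u)$, and $\Gamma^-(v)$ the set of labels with $B\in\cH^-_F(v)$. By~\eqref{eq:Hsize}, these sets have bounded size.

The blocks of $B$ that contain $e$ form a chain
\[
\{e\}=D_1\subsetneq D_2\subsetneq\dots\subsetneq D_r=B,\qquad r\le L.
\]
The \emph{ring} of an edge $g\in B$ is the least $j$ with $g\in D_j$. The \emph{stretches} of $B$ are its maximal subpaths with at least one edge and no edge of $F$. There are at most $f+1$ stretches.

\begin{definition}\label{def:cuts}
Let $Q$ be a shortest path in $\bG\setminus F$ and let $\ell=(B,e)$ be a label. For each stretch of $B$, list the edges it shares with $Q$ in the order of $Q$. Whenever $g$ is immediately followed in such a list by an edge of a different ring, call $\head(g)$ a \emph{cut point} of $\ell$. Let $X(\ell)$ be the set of cut points.
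\end{definition}

\begin{lemma}\label{lem:cuts}
We have $|X(\ell)|\le (f+1)(2f+3)L$.
\end{lemma}
\begin{proof}
Let $B$ be shortest in $\bG\setminus F'$, where $F'$ is a failure set, and fix a stretch $J$. Since $J$ lies on one side of $e$, its rings divide it into at most $L$ subpaths. Fix a vertex $s$ that separates two of them. Say that consecutive edges $g,g'$ in the list of $J$ \emph{cross forward} if $g$ is before $s$ and $g'$ is after $s$ on $J$. They \emph{cross backward} in the opposite case.

Consider a forward crossing. The case $\head(g)=\tail(g')=s$ occurs at most once. Otherwise $\head(g)$ precedes $\tail(g')$ on both $Q$ and $J$. The subpath of $Q$ between these vertices has no edge of $J$, so it differs from the subpath of $J$. Since $J$ avoids $F$, Observation~\ref{obs:cross} shows that this subpath of $Q$ contains an edge of $F'$. These subpaths are edge-disjoint for different crossings, so there are at most $f+1$ forward crossings in total.

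Forward and backward crossings alternate, so $s$ is crossed at most $2f+3$ times. Every cut point comes from a crossing. Summing over all $s$ and $J$ gives the bound.
\end{proof}

\section{Splitting a Single Pair}

We first describe what one node of the search tree stores, and then the tree.

\subsection{Hits and Proxies}

Unique shortest paths have constant VC-dimension~\cite{ADFGW11}. We need the same for replacement paths.

\begin{lemma}\label{lem:vcdim}
The replacement paths, viewed as subsets of $E$, have VC-dimension at most $4(2f+1)^3$.
\end{lemma}
\begin{proof}
Put $q=2f+1$. Suppose edges $g_1,\dots,g_s$ appear in this order on two replacement paths $P$ and $P'$. Suppose also that between any two consecutive ones, $P$ has an edge that is not on $P'$. Then Observation~\ref{obs:cross} charges each of the $s-1$ gaps to a distinct edge of one of the two failure sets. Hence $s\le q$.

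Let $A$ be shattered, and let $P_0$ be a replacement path containing $A$. Let $A_1$ consist of the first, third, fifth, \dots\ edges of $A$ along $P_0$, and choose $P_1$ with $P_1\cap A=A_1$. By the first paragraph, at most $q$ edges of $A_1$ can appear in the same order on $P_0$ and $P_1$. By the Erd\H{o}s--Szekeres argument, some $A_1'\subseteq A_1$ with $|A_1'|\ge|A_1|/q$ appears on them in opposite orders.

Let $A_2$ consist of the first, third, fifth, \dots\ edges of $A_1'$, and choose $P_2$ with $P_2\cap A=A_2$. Between any two edges of $A_2$, both $P_0$ and $P_1$ have an edge of $A_1'\setminus A_2$, which is not on $P_2$. So the order of $A_2$ on $P_2$ has no increasing and no decreasing subsequence of length $q+1$ relative to $P_0$. Thus $|A_2|\le q^2$, and $|A|\le 2q\cdot 2q^2$.
\end{proof}

The next lemma combines LP duality with sampling, as in the method of Alon and Kleitman~\cite{AK92}.

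\begin{lemma}\label{lem:hitproxy}
Let $u\ne v$ and $U\subseteq E$. There are a set $Z\subseteq U$ and a set $\cA$ of replacement paths from $u$ to $v$, both of bounded size, with the following property. For every failure set $F$ such that $Q=\pi_{\bG\setminus F}(u,v)$ exists, at least one of the following holds:
\begin{enumerate}[(i)]
\item $Q$ contains an edge of $Z$;
\item some $R\in\cA$ satisfies $\len{R}\le\len{Q}$ and $R\cap U\cap F=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
List all replacement paths from $u$ to $v$ as $R_1,\dots,R_N$ by increasing length. If $N=0$, take both sets empty. If $U=\emptyset$ and $N>0$, take $Z=\emptyset$ and $\cA=\{R_1\}$.

Otherwise, let $t\in\{0,\dots,N\}$ be largest such that some distribution $\mu$ on $U$ has $\mu(R_i\cap U)\ge 1/(2f)$ for all $i\le t$. Apply Theorem~\ref{thm:vc}(i) with $\delta=1/(2f)$, using Lemma~\ref{lem:vcdim}. This gives a set $Z\subseteq U$ of bounded size that meets $R_1,\dots,R_t$. If $t=N$, we take $\cA=\emptyset$.

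If $t<N$, the minimax theorem gives a distribution on $R_1,\dots,R_{t+1}$ under which each edge of $U$ lies on the random path with probability less than $1/(2f)$. Apply Theorem~\ref{thm:vc}(i) to the dual system, again with $\delta=1/(2f)$. We obtain a bounded multiset $\cA$ of these paths in which each edge of $U$ lies on a fraction less than $1/f$. Hence some path in $\cA$ avoids $U\cap F$. If (i) fails, then $Q$ is not among $R_1,\dots,R_t$, so this path is no longer than $Q$.
\end{proof}

\subsection{The Search Tree}

For each ordered pair $u\ne v$ we define a rooted tree $\cT(u,v)$ of depth at most $\Delta$. Each node carries a list $(B_1,\dots,B_l)$ of $l\le f$ admissible blocks. The root carries the empty list. A node also stores the sets $Z$ and $\cA$ of Lemma~\ref{lem:hitproxy} for $U=B_1\cup\dots\cup B_l$. We call the paths in $\cA$ its \emph{proxies}. A node of depth less than $\Delta$ has two kinds of children.
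\begin{description}
\item[Extend:] If $l<f$, then for each $R\in\cA$ and $B\in\cB(R)$, there is a child that appends $B$ to the list.
\item[Shrink:] For each $i\le l$ and $g\in Z\cap B_i$, deleting $g$ splits $B_i$ into two paths. For each maximal block $B$ of either path, there is a child that replaces $B_i$ by $B$.
\end{description}
Let $\cP(u,v)$ be the set of proxies of all nodes. By Lemmas~\ref{lem:partition} and~\ref{lem:shared}, each node has $\Ot(n^{f/L})$ children. Hence
\begin{equation}\label{eq:treesize}
|\cT(u,v)|,\ |\cP(u,v)|=\Ot(n^{f\Delta/L}).
\end{equation}

Given a failure set $F$, call the root \emph{active}. A child of an active node is active if its new block $B$ contains an edge of $F$. A proxy has at most $fL$ such blocks, and each pair $(i,g)$ yields at most $f$. So the number of active nodes is bounded.

We call a path from $u$ to $v$ \emph{found} if it is a proxy of an active node of $\cT(u,v)$. We let $Z_F(u,v)$ be the set of heads of all edges in the sets $Z$ of active nodes. This set has bounded size.

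\begin{lemma}\label{lem:split}
Let $Q$ be a shortest path in $\bG\setminus F$, and write $<$ for the order of its vertices. For any $u<v$, either $Q[u,v]$ is found, or there are
\begin{itemize}
\item a label $\ell\in\Gamma^+(u)\cap\Gamma^-(v)$,
\item a vertex $z\in Z_F(u,v)$ on $Q$, and
\item cut points $c,c'\in X(\ell)$,
\end{itemize}
such that $u<c<z\le c'<v$.
\end{lemma}

\begin{proof}
We descend through active nodes of $\cT(u,v)$. For each index $i$ of the current list, we maintain a label $\ell_i=(B_i^\circ,e_i)\in\Gamma^+(u)\cap\Gamma^-(v)$. The edges $e_i$ are distinct, and $B_i$ is a member of the chain $D_1\subsetneq\dots\subsetneq D_r$ of $\ell_i$. At each node we apply Lemma~\ref{lem:hitproxy} to $Q[u,v]=\pi_{\bG\setminus F}(u,v)$.

\begin{itemize}
\item \textbf{Case 1: some proxy $R$ has $\len{R}\le\len{Q[u,v]}$ and avoids $U\cap F$.}
If $R=Q[u,v]$, then this path is found and we stop. Otherwise $R$ is strictly shorter. Lemma~\ref{lem:shared} gives a block $B\in\cB(R)\cap\cH^+_F(u)\cap\cH^-_F(v)$ and an edge $e\in B\cap F$. Since $e$ is on $R$, it is not in $U$, so it differs from every $e_i$. In particular $l<f$. We move to the child that appends $B$, and set $\ell_{l+1}=(B,e)$.

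\item \textbf{Case 2: otherwise, $Q[u,v]$ contains an edge $g\in Z$.}
Choose $i$ with $g\in B_i$, and record $g$ as a \emph{hit} for $i$. If $i$ now has $2f+3$ hits, we stop. Otherwise let $j$ be the ring of $g$ for $\ell_i$. We have $j\ge2$ because $g\notin F$. After deleting $g$ from $B_i$, the maximal block containing $e_i$ is $D_{j-1}$. We move to the child that replaces $B_i$ by $D_{j-1}$.
\end{itemize}

There are at most $f$ moves in Case 1, and at most $2f+2$ moves in Case 2 for each index. The total is at most $\Delta$, so every child that we need exists.

Suppose we stop in Case 2, and set $\ell=\ell_i$. The rings of the hits for $i$ strictly decrease, so they are distinct. No hit is in $F$, and $B_i^\circ$ has at most $f+1$ stretches. Hence three hits lie in one stretch. Call them $g_1,g_2,g_3$ in the order of $Q$, and let $z=\head(g_2)\in Z_F(u,v)$.

In the list of this stretch from Definition~\ref{def:cuts}, the ring changes between $g_1$ and $g_2$. This gives a cut point $c$ with $u<\head(g_1)\le c\le\tail(g_2)<z$. The ring also changes between $g_2$ and $g_3$, which gives a cut point $c'$ with $z\le c'\le\tail(g_3)<v$.
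\end{proof}

\section{Exact Distances under Multiple Failures}

We use Lemma~\ref{lem:split} twice. In Section~\ref{sec:rounds} it bounds the number of rounds of a query. In Section~\ref{sec:positions} it lets us locate failures on proxies. Section~\ref{sec:together} then proves the main theorems.

\subsection{A Bounded Number of Rounds}\label{sec:rounds}

For a query $(x,y,F)$ with $x\ne y$, define
\[
Y_0=\{x,y\},\qquad Y_{t+1}=Y_t\cup\bigcup_{u,v\in Y_t,\ u\ne v}Z_F(u,v).
\]

\begin{lemma}\label{lem:rounds}
There is a bounded integer $T$ such that, for every query for which $Q=\pi_{\bG\setminus F}(x,y)$ exists, $Q$ is a concatenation of found paths with endpoints in $Y_T$.
\end{lemma}

\begin{proof}
For a label $\ell$ and vertices $u<v$ of $Q$, let $\tau_\ell(u,v)$ be the number of cut points of $\ell$ strictly between $u$ and $v$. Fix an ordering of each set $\Gamma^+(u)$ and each set $\Gamma^-(v)$.

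We assign a \emph{type} to each pair $u\le v$. If $u=v$ or $Q[u,v]$ is found, the type is \emph{easy}. Otherwise, fix a label $\ell=\ell(u,v)$ as in Lemma~\ref{lem:split}. The type then consists of the index of $\ell$ in $\Gamma^+(u)$, its index in $\Gamma^-(v)$, and $\tau_\ell(u,v)$. By~\eqref{eq:Hsize} and Lemma~\ref{lem:cuts}, the number of types is at most some bounded $\rho$. Note that
\begin{equation}\label{eq:samelabel}
\text{two non-easy pairs of equal type with the same source or the same target have the same label.}
\end{equation}
By Ramsey's theorem there is a bounded $T$ such that every coloring of the pairs of $\{0,\dots,T\}$ with $\rho^2$ colors has a monochromatic set of size four.

\subparagraph*{A nested sequence:}
Call a subpath of $Q$ \emph{solved} if it is a concatenation of found paths with endpoints in $Y_T$. Suppose that $Q$ is not solved. We choose unsolved subpaths
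\[
Q=Q[u_0,v_0]\supseteq Q[u_1,v_1]\supseteq\dots\supseteq Q[u_T,v_T],
\]
where $u_t<v_t$ are consecutive among the vertices of $Y_t$ on $Q$. This is possible because $Y_{t+1}$ divides $Q[u_t,v_t]$ into such subpaths, and they cannot all be solved.

For $i<j$ we have $u_i\le u_j<v_j\le v_i$. Color $\{i,j\}$ by the type of $(u_i,v_j)$ together with the type of $(v_j,v_i)$. Let $i<j<k<m$ be a monochromatic set.

\subparagraph*{The pair $(u_i,v_j)$ is easy:}
Suppose not. By~\eqref{eq:samelabel}, the pairs $(u_i,v_j)$, $(u_i,v_m)$ and $(u_k,v_m)$ all have the same label $\ell$. Their types agree, so $\tau_\ell(u_k,v_m)=\tau_\ell(u_i,v_j)$.

Let $z,c,c'$ be given by Lemma~\ref{lem:split} for $(u_i,v_j)$. Since $u_i,v_j\in Y_j$, we have $z\in Y_{j+1}\subseteq Y_k$. Hence $z$ is not strictly between $u_k$ and $v_k$. It follows that $Q[u_k,v_m]$ is contained in $Q[u_i,z]$ or in $Q[z,v_j]$. In the first case $c'$ is not an inner vertex of $Q[u_k,v_m]$, and in the second case $c$ is not. Either way $\tau_\ell(u_k,v_m)<\tau_\ell(u_i,v_j)$, a contradiction.

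\subparagraph*{The pair $(v_j,v_i)$ is easy:}
Suppose not. By~\eqref{eq:samelabel}, the pairs $(v_j,v_i)$, $(v_k,v_i)$ and $(v_k,v_j)$ all have the same label $\ell$. They also have the same value of $\tau_\ell$, which is positive by Lemma~\ref{lem:split}. This contradicts
\[
\tau_\ell(v_k,v_i)\ge\tau_\ell(v_k,v_j)+\tau_\ell(v_j,v_i).
\]

Thus $Q[u_i,v_j]$ is found, and $Q[v_j,v_i]$ is found or has no edge. So $Q[u_i,v_i]$ is solved, contrary to its choice.
\end{proof}

Since $T$ and the sizes of the sets $Z_F(u,v)$ are bounded, so is $|Y_T|$. Let $\cP=\bigcup_{u\ne v}\cP(u,v)$. By~\eqref{eq:treesize} and the choice of $L$, we have $|\cP|=\Oh(n^{2+\eps})$. Lemma~\ref{lem:rounds} therefore proves Main Theorem~\ref{thm:restore}.

\subsection{Locating Failures on Stored Paths}\label{sec:positions}

\begin{lemma}\label{lem:anchors}
Every replacement path $R$ has a bounded set of vertices, called its \emph{anchors}, with the following property. Each vertex $w$ of $R$ is an anchor, or is preceded by an anchor $a$ with $R[a,w]\in\cP(a,w)$.
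\end{lemma}
\begin{proof}
Let $R$ be shortest in $\bG\setminus F$. Define labels and cut points for this failure set $F$ and for $Q=R$. For a vertex $a$ of $R$, let
\[
X^+(a)=\bigcup_{\ell\in\Gamma^+(a)}X(\ell),\qquad X^-(a)=\bigcup_{\ell\in\Gamma^-(a)}X(\ell).
\]
By~\eqref{eq:Hsize} and Lemma~\ref{lem:cuts}, all these sets have size at most some bounded $K$. Let $A_0$ contain only the first vertex of $R$, and let $A_{t+1}=A_t\cup\bigcup_{a\in A_t}X^+(a)$. The anchors are the elements of $A_K$. There are at most $(K+1)^K$ of them.

Fix $w$, and let $a_t$ be the last vertex of $A_t$ at or before $w$. Suppose that $a_t\ne w$ and $R[a_t,w]\notin\cP(a_t,w)$ for every $t\in\{0,\dots,K\}$. For each such $t$, Lemma~\ref{lem:split} gives a cut point $c_t\in X^+(a_t)\cap X^-(w)$ with $a_t<c_t<w$. Then $c_t\in A_{t+1}$, so $a_t<c_t\le a_{t+1}$. Hence $c_0,\dots,c_K$ are $K+1$ distinct elements of $X^-(w)$, which is impossible.
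\end{proof}

\begin{lemma}\label{lem:positions}
There is a structure of size $\Ot(n^{2+(f\Delta+1)/L})$ that, given a pointer to $R\in\cP$ and a vertex $w$, decides in $\Oh(1)$ time whether $w$ is on $R$, and if so returns its position.
\end{lemma}
\begin{proof}
For each vertex $a$, form the trie of the following paths, viewed as sequences of vertices:
\begin{itemize}
\item all paths of $\cP$ that start at $a$, and
\item the suffix starting at $a$ of each $R\in\cP$ that has $a$ as an anchor.
\end{itemize}
Number the nodes of the trie in preorder. These numbers are at most $n^{\Oh(1)}$. We discard the trie and keep only the following data.

For each pair $(a,w)$ and each $P\in\cP(a,w)$, keep the number of edges of $P$ and the interval of numbers in the subtree of $P$. No path of $\cP(a,w)$ is a prefix of another, so these intervals are disjoint. We store them using Lemma~\ref{lem:search}. For each $R\in\cP$ and each of its anchors $a$, keep $a$, its position on $R$, and the number of the suffix of $R$ starting at $a$. The size bound follows from~\eqref{eq:treesize}.

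\subparagraph*{Query:}
If $w$ is an anchor of $R$, return its position. Otherwise, for each anchor $a$, search for the number of its suffix among the intervals of $(a,w)$. The search succeeds exactly when some $P\in\cP(a,w)$ is a prefix of that suffix. In that case $w$ is on $R$, and its position is that of $a$ plus the number of edges of $P$. By Lemma~\ref{lem:anchors}, if $w$ is on $R$ then some search succeeds.
\end{proof}

An edge $(p,q)$ lies on $R$ exactly when $q$ is in the position after $p$. So Lemma~\ref{lem:positions} also locates edges.

\subsection{Putting Everything Together}\label{sec:together}

\begin{proof}[Proof of Main Theorem~\ref{thm:main}]
We first treat edge failures.

\subparagraph*{Preprocessing:}
We store all trees $\cT(u,v)$ and the structure of Lemma~\ref{lem:positions}. A proxy is represented by a pointer to a record with its weight, its number of edges and its anchor data. Every block in a list is a subpath of the proxy at which its index was created. We represent the block by this proxy and an interval of edge positions on it.

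We index the children of each node using Lemma~\ref{lem:search}. For each proxy $R$ and level $k$, the $k$-blocks in $\cB(R)$ are disjoint intervals on $R$. For each pair $(i,g)$, the blocks of the corresponding shrink children are disjoint intervals on the proxy of $B_i$. Each of these families gets one search structure.

\subparagraph*{Query:}
If $x=y$, return $0$. Otherwise, note that we can list the active nodes of any tree $\cT(u,v)$ in $\Oh(1)$ time. At an active node, we locate the edges of $F$ on the relevant proxies by Lemma~\ref{lem:positions}. Searching for these positions gives the active children.

We can therefore compute $Y_T$, and all found paths between its vertices, in $\Oh(1)$ time. We use Lemma~\ref{lem:positions} to discard the found paths that contain an edge of $F$. We then form a graph on $Y_T$ with one edge for each remaining path. This graph has bounded size. We run Bellman--Ford on it, comparing first by weight and then by the number of edges of $\bG$, and return the resulting weight from $x$ to $y$.

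\subparagraph*{Correctness:}
Every walk in the small graph represents a walk in $\bG\setminus F$ of the same weight. So the answer is at least $d_{\bG\setminus F}(x,y)$, and it is $\infty$ if $y$ is unreachable. If $y$ is reachable, Lemma~\ref{lem:rounds} shows that the small graph contains a walk representing $\pi_{\bG\setminus F}(x,y)$. The answer is therefore exact. The walk we obtain has the fewest edges among the walks of minimum weight, so it is a path.

\subparagraph*{Reporting the path:}
For each $R\in\cP$, store its first edge and a decomposition of the rest of $R$ into a bounded number of paths of $\cP$. Such a decomposition exists by Lemma~\ref{lem:rounds}, since the rest is a replacement path. We expand the answer using a stack. Each step pops a path, outputs its first edge and pushes the decomposition of the rest. This takes $\Oh(1)$ time per edge.

\subparagraph*{Size and preprocessing time:}
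By~\eqref{eq:treesize} and Lemmas~\ref{lem:search} and~\ref{lem:positions}, the total size is $\Ot(n^{2+(f\Delta+1)/L})$. Since $(f\Delta+1)/L<\eps$, this is $\Oh(n^{2+\eps})$.

There are polynomially many failure sets, replacement paths and admissible paths, and we can enumerate them. The sets in Lemma~\ref{lem:hitproxy} have bounded size, so we can find them by exhaustive search, testing each candidate against all failure sets. The centers, the sets $\cB(R)$, the anchors and the tries are built as in the proofs above. All of this takes deterministic polynomial time.

\subparagraph*{Vertex failures:}
Replace each vertex $w$ by an edge $(w_{\mathrm{in}},w_{\mathrm{out}})$ of weight zero, and each edge $(p,q)$ by an edge $(p_{\mathrm{out}},q_{\mathrm{in}})$ of the same weight. The new graph has $2n$ vertices and no negative cycle. Each failure in $\bG$ becomes one edge failure, and we query from $x_{\mathrm{in}}$ to $y_{\mathrm{out}}$.
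\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:updates}]
For (i), replace each edge by two opposite edges and build the oracle for $2f$ failures.

For (ii), treat a weight change as a failure followed by an insertion, and ignore inserted edges at failed vertices. Consider $x$, $y$ and the endpoints of the inserted edges. Query the distances between all pairs of these at most $2f+2$ vertices under the failures. Then add the inserted edges and run Bellman--Ford on this graph of bounded size.
\end{proof}

\end{document}
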